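\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\overline{\mathbb C}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Absolutely continuous invariant measures]{On absolutely continuous invariant measures and the Ruelle operator of a rational map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no rational map has an absolutely continuous invariant probability measure of zero entropy on its Julia set. No assumption is made on the critical orbits. This classifies the absolutely continuous invariant probability measures of rational maps, and proves the conjecture of Cabrera and Makienko that a generic rational map is weakly dissipative.
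\end{abstract}

\maketitle

\section{Motivation and main results}

Throughout, $R$ is a rational map of degree at least two, $J(R)$ is its Julia set, $Crit(R)$ is its critical set, and
$$P(R)=\overline{\bigcup_{n>0}R^n(Crit(R))}$$
is its \textit{postcritical set}. Area and absolute continuity refer to Lebesgue measure on the sphere $\bC$. The \textit{Ruelle operator} acts on $L_1(\C)$ by
$$R_*\phi(z)=\sum_{R(u)=z}\frac{\phi(u)}{R'(u)^2}.$$

Avila \cite{Avila}, Levin \cite{Levin} and Makienko \cite{Mak} approached the Fatou conjecture through the series $\sum 1/(R^n)'(v)$, where $v$ is a critical value. Cabrera, Makienko and Poirier \cite{CMP} carried this approach over to divergent series. In \cite{Levin,Mak,CMP} the stability of $R$ produces a fixed point $\phi$ of $R_*$, and one has to show that no such fixed point exists. This is easy unless $\phi$ vanishes off $P(R)$. That possibility is set aside by a hypothesis: the Mergelyan condition in \cite{CMP}, or weak dissipativity in \cite{CMaut}. See also \cite{CMfix,LevinFix}.

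If $R_*\phi=\phi$, then $|\phi|$ is the density of a finite invariant measure. So these hypotheses stand in for the answer to a basic question of measurable dynamics.

\smallskip
\textit{Which absolutely continuous invariant probability measures can a rational map have?}
\smallskip

On the Fatou set, Poincar\'e recurrence confines such a measure to the Siegel disks and Herman rings, where it is an average of the invariant measures on the invariant curves. On the Julia set there are the Latt\`es examples and the maps of Rees \cite{Rees}. Their measures have positive Lyapunov exponent, and this case is understood by the work of Ledrappier \cite{Led} (see also \cite{Dobbs}).

\begin{theorem}\label{th.known}
Let $\nu$ be an absolutely continuous invariant probability measure on $J(R)$ whose Lyapunov exponent is positive almost everywhere. Then $J(R)=\bC$, and $\nu$ is ergodic and equivalent to area.
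\end{theorem}

By a theorem of Lyubich \cite{Lyu}, any other such measure on $J(R)$ lives on $P(R)$. This does not settle the question. The postcritical set may fill the Julia set, and a nowhere dense Julia set may have positive area \cite{BC,AL}. Our first main theorem says that there are no other measures.

\begin{theorem}\label{th.measures}
Let $R$ be any rational map, and let $\nu$ be an absolutely continuous invariant probability measure with $\nu(J(R))=1$. Then $\nu$ has positive Lyapunov exponent and positive entropy. Consequently $J(R)=\bC$, the measure $\nu$ is ergodic and equivalent to area, and it is the only absolutely continuous invariant probability measure of $R$.
\end{theorem}

In particular, if the Fatou set is not empty, then every invariant probability measure on $J(R)$ is singular.

A measure of zero exponent would make $R$ an injective isometry of a measurable metric. Our second main theorem excludes this, even if the metric has infinite total area.

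\begin{theorem}\label{th.metric}
Let $K\subset J(R)$ be a measurable set such that $R(K)\subset K$ and $R$ is injective on $K$. Suppose that there is a measurable function $\rho:K\to(0,\infty)$ with
$$\rho(R(z))\,|R'(z)|=\rho(z)\qquad\text{for } z\in K.$$
Then $K$ has zero area.
\end{theorem}

We draw two consequences for the instability problem.

\begin{corollary}\label{cor.ruelle}
Let $\phi\in L_1(\C)$ be non-zero on a subset of $J(R)$ of positive area.
\begin{enumerate}
\item If $R_*\phi=\lambda\phi$ with $|\lambda|=1$, then $J(R)=\bC$ and $\phi\neq0$ almost everywhere. If $\lambda=1$, then $R$ is a flexible Latt\`es map.
\item If $J(R)\ne\bC$, then $\frac1n\sum_{j<n}|R_*^j\phi|\to0$ in measure on $J(R)$.
\end{enumerate}
\end{corollary}

Cabrera and Makienko \cite{CMaut} call $R$ \textit{weakly dissipative} if the strongly conservative set of $R$ meets $P(R)$ in zero area. Equivalently, $P(R)$ is null for every absolutely continuous invariant probability measure. They assume this in their main instability theorems, and conjecture that it holds for a generic map.

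\begin{corollary}\label{cor.weak}
Every rational map with $P(R)\neq\bC$ is weakly dissipative. So is every structurally stable map. Hence weak dissipativity holds on an open and dense set of rational maps of each degree.
\end{corollary}

Let us compare these results with related work.

\begin{itemize}
\item Theorem \ref{th.metric} concerns the modulus of the derivative, while the invariant line field problem concerns its argument. A solution of the latter problem has been announced by Ye, Chen and Zhao \cite{YCZ}. We know of it only at second hand and do not use it. It would also give the case $\lambda=1$ of Corollary \ref{cor.ruelle}(1), but an invariant density does not by itself provide a line field.

\item The hyperbolic area method of Ye \cite{Ye} has recently led to zero area theorems for wandering sets \cite{PRW} and for nested little Julia sets \cite{Pet}; see also \cite{Lim}. Our set $K$ is recurrent, and no renormalization is assumed.

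\item For holomorphic germs, Biswas \cite{Biswas} constructed hedgehogs of positive area, and a germ is injective on its hedgehog. Our argument is global. It uses twice that $R$ has finitely many critical points, in Propositions \ref{prop.return} and \ref{prop.flow}.

\item We do not prove that either of the two hypotheses of Theorem \ref{th.metric}, injectivity or the invariant metric, is sufficient alone.
\end{itemize}

\textbf{The method.} We show that the returns of a density point of $K$ behave like those of a point in a rotation domain. A count of postcritical points shows that the closest returns are univalent on very large disks, and then that they are almost translations. A winding number argument shows that these translations are parallel. The orbit therefore lies on a sequence of almost invariant closed curves. Two such sequences trap an open set, which then belongs to the Fatou set.

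Several ideas are borrowed. The count is a planar version of the smallest interval argument of real dynamics, and Lemma \ref{lem.count} is related to a lemma of Benjamini and Schramm \cite{BS}. Proposition \ref{prop.flow} combines the Wiman--Valiron method \cite{Hayman} with Fatou's argument that an attracting petal meets a critical orbit. Proposition \ref{prop.drift} is an argument of Poincar\'e--Bendixson type. Our curves play a role like that of the quasi-invariant curves of P\'erez-Marco \cite{PM}.

\section{Preliminary results}

We write $B(x,r)$ for the Euclidean disk. Koebe's theorem means the one-quarter and distortion theorems. Many statements below concern sequences of data. We suppress the index of the sequence, use $o(\cdot)$ and $O(\cdot)$ with respect to it, and pass to subsequences freely.

\begin{definition}
Let $P\subset\C$ be finite. A disk $B(x,\ell)$ is \textit{$\delta$-crowded by $P$} if $B(x,3\ell)$ contains at least $1/(100\delta)$ points of $P$ whose mutual distances are at least $\delta\ell$.
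\end{definition}

\begin{lemma}\label{lem.count}
For every $\eps\in(0,1)$ there is $\delta\in(0,10^{-3})$ with the following property. Among any list of more than $\eps|P|$ disks that are $\delta$-crowded by $P$, there are two, $B(x,\ell)$ and $B(x',\ell')$, with
$$\ell/2\le\ell'\le2\ell\qquad\text{and}\qquad|x-x'|\le\eps\min(\ell,\ell').$$
\end{lemma}

\begin{proof}
Let $\delta=2^{-k}$ with $k$ large. For a half-open dyadic square $Q$, let $n(Q)$ be the number of its subsquares of relative size $\delta$ that meet $P$. Let $n_g$ be the number of dyadic squares of side $2^{-g}$ that meet $P$. This number is non-decreasing in $g\in\mathbb Z$ and at most $|P|$. Thus
$$\sum_{Q\cap P\neq\emptyset}(n(Q)-1)=\sum_g(n_{g+k}-n_g)\le k|P|.$$
Suppose that $B(x,\ell)$ is $\delta$-crowded. At most $49$ dyadic squares with side in $[\ell,2\ell)$ meet $B(x,3\ell)$, so one of them has $n(Q)\ge c2^k$, with $c>0$ absolute. Assign this square to the disk. By the displayed inequality, at most $Ck2^{-k}|P|$ squares are assigned. If no two disks are as in the statement, each square is assigned at most $C\eps^{-2}$ times. It remains to take $k$ with $C^2\eps^{-2}k2^{-k}\le\eps$.
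\end{proof}

\begin{lemma}\label{lem.WV}
Let $X\not\equiv0$ run through a sequence of holomorphic functions on disks exhausting $\C$, with $X\to0$ locally uniformly. Put $m(r)=\max_{|z|=r}|X(z)|$, and suppose that $m(r)/m(1)\to\infty$ for some $r>1$. Then there are bounded points $x$, complex numbers $s\to0$ and positive numbers $\eta\to0$ such that
$$\frac{X(x+sw)}{\eta s}\to e^w\qquad\text{locally uniformly in } w\in\C.$$
\end{lemma}

\begin{proof}
The function $\beta(u)=\log m(e^u)$ is convex. Let $v(u)$ be its right derivative and let $u_0=\log r$, so that $v(u_0)\to\infty$. Put $L=v(u_0)^{1/3}$ and $u_{i+1}=u_i+L/v(u_i)$. As long as $v(u_{i+1})>(1+1/L)v(u_i)$, these points stay below
$$u_0+L(L+1)/v(u_0)<u_0+1,$$
where $v$ is bounded. So there is a first $i$ with $v(u_{i+1})\le(1+1/L)v(u_i)$.

Let $v=v(u_i)$, and let $u^*$ be the midpoint of $[u_i,u_{i+1}]$. Choose $x$ with $|x|=e^{u^*}$ and $|X(x)|=m(|x|)$. For $|\re w|\le L/2$ we have
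$$\log|X(xe^{w/v})/X(x)|\le\re w+|\re w|/L.$$
Every limit of $X(xe^{w/v})/X(x)$ is thus an entire function bounded by $|e^w|$ and equal to $1$ at $0$. Hence it is $e^w$. With $s=x/v$ we get $X(x+sw)/X(x)\to e^w$.

Since $\beta(u^*)+v\le\beta(u^*+1)\le0$, the number $\eta=|X(x)/s|$ is at most $ve^{-v}$. Finally replace $x$ by $x+i\theta s$, where $\theta\in[0,2\pi)$ satisfies $e^{i\theta}X(x)/s=\eta$.
\end{proof}

Chains are finite linear combinations of piecewise smooth paths in $\C$, and $\ind(\Gamma,u)$ is the winding number of a cycle $\Gamma$ around $u$. Maps act on chains by composition. For a rational map $G$, let $U(G)$ be the set of $x\in\C$ such that $G(x)\neq\infty$ and $|G'-1|\le1/2$ on the closed disk with center $x$ and radius $2|G(x)-x|$.

\begin{lemma}\label{lem.index}
If $\Gamma$ is a cycle in $U(G)$ and $u\in U(G)\setminus\Gamma$, then
$$\ind(G\Gamma,G(u))=\ind(\Gamma,u).$$
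\end{lemma}

\begin{proof}
By homotopy invariance, it is enough to show that $G_t(x)=(1-t)x+tG(x)$ is injective on $U(G)$ for $0\le t\le1$. Suppose that $G_t(x)=G_t(x')$ and $|G(x')-x'|\le|G(x)-x|$. Then $x'$ lies in the closed disk attached to $x$. On this disk $\re G_t'>0$, so $x=x'$.
\end{proof}

Our cycles come from pairs of iterates. Put $S_n=1+R+\dots+R^{n-1}$, as an operator on chains. Let $\alpha$ be a path from $x$ to $R^n(x)$, and $\beta$ a path from $x$ to $R^m(x)$. Since $(R-1)S_n=R^n-1$, the chain
\begin{equation}\label{eq.cycle}
\Gamma(n,m)=S_m\alpha-S_n\beta
\end{equation}
is a cycle. In our applications none of the paths involved will pass through $\infty$. This cycle is almost invariant:
\begin{equation}\label{eq.defect}
R^j\Gamma(n,m)-\Gamma(n,m)=S_j\Lambda,\qquad\Lambda=(R^m-1)\alpha-(R^n-1)\beta.
\end{equation}
Suppose that $\Gamma^\pm$ are given by \eqref{eq.cycle} for two choices $x^\pm,\alpha^\pm,\beta^\pm$, and that $\sigma$ is a path from $x^-$ to $x^+$. Then
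\begin{equation}\label{eq.base}
\Gamma^--\Gamma^+=S_mQ_n-S_nQ_m,
\end{equation}
where $Q_n$ and $Q_m$ are the loops
$$Q_n=\alpha^-+R^n\sigma-\alpha^+-\sigma,\qquad Q_m=\beta^-+R^m\sigma-\beta^+-\sigma.$$

\section{The returns of a density point}\label{sec.returns}

In this section and in Section \ref{sec.isometric} we assume, for a contradiction, that the set $K$ of Theorem \ref{th.metric} has positive area.

Passing to an iterate and conjugating, we may assume that $R$ has a set $Z$ of three repelling fixed points, with $\infty\in Z$. Remove from $K$ the grand orbits of all critical and all periodic points. By the theorems of Lusin and Egorov, there are compact sets $K_1\subset K_0\subset K$ of positive area such that $\rho$ is continuous on $K_0$ and
$$\frac{\operatorname{area}(K_0\cap B(y,r))}{\pi r^2}\to1\quad\text{as } r\to0,\quad\text{uniformly for } y\in K_1.$$
The letter $y$ always denotes a point of $K_1$, and $y_n=R^n(y)$. The point $y$ is allowed to vary along our sequences. Therefore \textit{all the estimates are uniform in $y\in K_1$}.

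\begin{lemma}\label{lem.small}
Let $\Omega\subset\C$ be a fixed domain and let $s\to0$. If the maps $w\mapsto R^j(y+sw)$ omit $Z$ on $\Omega$, then the image of each compact subset of $\Omega$ has spherical diameter tending to $0$. Here $j\geq0$ may vary arbitrarily.
\end{lemma}

\begin{proof}
Otherwise, by Montel's theorem, the maps have a non-constant limit. They send a subset of asymptotically full measure into $K$. So $K$ has full measure in some open set. This open set lies in $J(R)$, and hence one of its images is the whole sphere. Then $K$ has full measure in $\bC$, and $R$ cannot be injective on it.
\end{proof}

\begin{lemma}\label{lem.cancel}
Let $\phi:B(x,s)\to\C$ be univalent, and put $s'=|\phi'(x)|s$. Suppose that
$$s,s'\to0,\qquad|x-y|=O(s),\qquad|\phi(x)-y|=O(s'),$$
and that $R^i\circ\phi=R^j$ with $0\le i\le j$. Then eventually $\phi=R^{j-i}$, and $|\phi'|\to1$ uniformly on $B(x,s/2)$.
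\end{lemma}

\begin{proof}
By Koebe's theorem, the points $u\in B(x,3s/4)$ with $u\in K_0$ and $\phi(u)\in K_0$ fill a proportion of this disk that tends to $1$. Since $R^i$ is injective on $K$, we have $\phi(u)=R^{j-i}(u)$ at these points, and hence everywhere. At the same points $|\phi'(u)|=\rho(u)/\rho(\phi(u))\to1$. The last assertion follows because $\log|\phi'(x+sw)|$ is equicontinuous on $|w|\le3/4$.
\end{proof}

Let $g_n$ be the branch of $R^{-n}$ that sends $y_n$ to $y$. Let $B(y_n,\ell_n)$ be the largest disk that is disjoint from $Z$ and on which $g_n$ exists. Put
$$r_n=\ell_n/|(R^n)'(y)|.$$
Inverse branches on subsets of $\C$ take finite values, because $\infty$ is fixed. By Koebe's theorem, all the maps $R^j$ with $j\le n$ are univalent and omit $Z$ on $B(y,r_n/4)$. It follows that $r_n\le16r_j$ for $j\le n$. Since $K_1$ is a compact subset of $J(R)$, Montel's theorem shows that $r_n\to0$ uniformly.

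The set
$$P_n=Z\cup\bigcup_{j=1}^nR^j(Crit(R))$$
contains the critical values of $R^n$ and has $O(n)$ points. We ignore its point $\infty$ when we speak of crowded disks.

\begin{lemma}\label{lem.crowded}
Fix $\delta\in(0,10^{-3})$. For all large $n$, the disk $B(y_n,\ell_n)$ is $\delta$-crowded by $P_n$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $n\to\infty$. Use the coordinate $w=(z-y_n)/\ell_n$ near $y_n$, and the coordinate $(z-y)/r_n$ near $y$. Then $g_n(0)=0$ and $|g_n'(0)|=1$.

The part of $P_n$ in $|w|<3$ is covered by fewer than $1/(100\delta)$ disks of radius $\delta$. Along a subsequence, it is therefore covered by finitely many fixed closed disks whose diameters add up to at most $1/25$. Choose a circle $\gamma=\{|w|=t\}$ with $2<t<3$, and a radial segment $I$ from $\{|w|=1/2\}$ to $\gamma$, both disjoint from these disks. A fixed neighborhood of $I\cup\gamma$ misses $P_n$.

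Continue $g_n$ along $I$ and then once around $\gamma$. This takes a bounded number of disks of fixed radius. By Koebe's theorem, the resulting branches are bounded and have derivatives bounded above and below. Let $g$ and $\tilde g$ be the branches before and after the turn. Lemma \ref{lem.cancel}, applied to $\phi=\tilde g\circ g^{-1}$ with $i=j=n$, gives $g=\tilde g$. So $g$ is single valued, and hence univalent, on a fixed annulus around $\gamma$. We may assume that it converges there to a univalent map.

Let $\Delta$ be the Jordan domain bounded by $g(\gamma)$. The maps $R^j$, $j\le n$, omit $Z$ on a fixed neighborhood of the limit curve. By Lemma \ref{lem.small}, the spherical diameter of $R^j(\partial\Delta)$ tends to $0$ uniformly in $j\le n$. The same is true of $R^j(\Delta)$, by induction on $j$. Indeed, if $R^j(\Delta)$ is small, then $R^{j+1}(\Delta)$ lies in a small spherical disk. By the maximum principle its diameter is then at most twice that of $R^{j+1}(\partial\Delta)$. Since $R^n$ is injective on $\partial\Delta$, it maps $\Delta$ conformally onto one of the two sides of $\gamma$.

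We claim that $R^n(\Delta)$ misses $Z$. Suppose that $x\in\Delta$ and $R^n(x)=\zeta\in Z$. In the original coordinate, the distance from $x$ to $\partial\Delta$ is at least a fixed multiple of $r_n$. By Koebe's theorem, $\phi=(R^n|_\Delta)^{-1}\circ R^{n+1}$ is defined and univalent on $B(x,cr_n)$ for a fixed $c>0$. It fixes $x$, with the multiplier of $\zeta$. This contradicts Lemma \ref{lem.cancel}.

Thus $R^n(\Delta)$ is the disk $B(y_n,t\ell_n)$, and it misses $Z$. The inverse of $R^n|_\Delta$ agrees with $g$ near $\gamma$. Going back along $I$, we see that it extends $g_n$. This contradicts the maximality of $\ell_n$.
\end{proof}

\begin{proposition}\label{prop.return}
For each fixed integer $M\ge1$, as $t\to\infty$,
$$\min_{1\le p\le t}|y_p-y|=o(r_{Mt}).$$
\end{proposition}

\begin{proof}
Let $\eps>0$ be small, and in particular such that $\eps|P_{(M+1)t}|<t$ for all $t$. Take $\delta$ from Lemma \ref{lem.count}. For large $t$, the $t$ disks $B(y_n,\ell_n)$ with $Mt<n\le(M+1)t$ are $\delta$-crowded by $P_{(M+1)t}$. So there are $n<m$ in this range with $\ell_n/2\le\ell_m\le2\ell_n$ and $|y_n-y_m|\le\eps\ell_n$.

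By Koebe's theorem, $\phi=g_n\circ R^m$ is univalent on $B(y,cr_m)$ for an absolute $c>0$. Moreover $|\phi'(y)|r_m$ is comparable to $r_n$, and $|\phi(y)-y|\le4\eps r_n$. Lemma \ref{lem.cancel} gives $\phi=R^{m-n}$. Hence $|y_{m-n}-y|\le64\eps r_{Mt}$.
\end{proof}

In particular $y$ is recurrent. Define times $q_k$ and distances $d_k$ by
$$q_1=1,\qquad d_k=|y_{q_k}-y|,\qquad q_{k+1}=\min\{n\ge1:|y_n-y|<d_k/2\}.$$
Then $q_{k+1}>q_k$, $d_{k+1}<d_k/2$, and
\begin{equation}\label{eq.first}
|y_n-y|\ge d_k/2\qquad\text{for } 0<n<q_{k+1}.
\end{equation}
Each $q_k$ is bounded on $K_1$. This follows by induction from Proposition \ref{prop.return}, since $K_1$ is compact and contains no periodic points. When $k$ is understood, we write
$$F=R^{q_k},\qquad G=R^{q_{k+1}},\qquad a=F(y)-y,\qquad b=G(y)-y.$$

\begin{definition}
An integer $n$ is an \textit{$M$-return of level $k$} if $0\le n\le Mq_{k+1}$ and $R^n$ sends some point of $B(y,Md_k)$ into $B(y,Md_k)$. A \textit{return} is an $M$-return for some $M$ that stays fixed as $k\to\infty$.
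\end{definition}

\begin{lemma}\label{lem.levels}
Fix $M$ and let $k\to\infty$. Put $B=B(y,Md_k)$, and let $0\le i\le j\le Mq_{k+1}$.
\begin{enumerate}
\item The map $R^j$ is univalent and omits $Z$ on $B$, and $(R^j)'/(R^j)'(y)\to1$ uniformly on $B$.
\item If $n$ is a return, then $(R^n)'\to1$ uniformly on $B$. Thus $R^n(x)=x+(y_n-y)+o(d_k)$ on $B$.
\item If $n,n'$ are returns and $0<n'-n<q_{k+1}$, then $|y_{n'}-y_n|\ge d_k/3$. In particular the number of $M$-returns is bounded.
\item If $u,u'\in B$ and $R^j(u)=R^i(u')$, then $u'=R^{j-i}(u)$.
\item If $n$ is a return, then $R^j(B)\subset U(R^n)$.
\item If $n$ is a return with $0<n<q_{k+1}$, and $1\le p\le M$, then $pn$ is not a multiple of $q_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1). Proposition \ref{prop.return} and \eqref{eq.first} give $r_{Mq_{k+1}}/d_k\to\infty$. Now use Koebe's theorem.

Part (2). Let $n\ge1$ and $\lambda=(R^n)'(y)$. If $\lambda\to0$, then $R^n$ maps a disk around $y$ into itself, which is impossible since $y\in J(R)$. By Lemma \ref{lem.small} we have $\lambda d_k\to0$. So Lemma \ref{lem.cancel} applies to $\phi=R^n$ with $s=d_k$, and $|\lambda|\to1$.

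Put $\lambda_k=(R^{q_k})'(y)$. By Part (1), the identity $R^n(y_{q_k})=R^{q_k}(y_n)$ reads
$$(\lambda-1)a=(\lambda_k-1)(y_n-y)+o(d_k).$$
For $n=q_{k+1}$ this gives $|\lambda_{k+1}-1|\le\frac12|\lambda_k-1|+o(1)$. Hence $\lambda_k\to1$, uniformly in $y$. For general $n$ it then gives $\lambda\to1$.

Part (3). The map $R^{n'-n}$ sends $y_n$ to $y_{n'}$, so $n'-n$ is a return. Apply Part (2) and \eqref{eq.first}.

Part (4). Let $z=R^j(u)$. Since $F$ commutes with $R$, the number $F(z)-z$ equals both $(R^j)'(y)a(1+o(1))$ and $(R^i)'(y)a(1+o(1))$. So the two derivatives are asymptotic. Lemma \ref{lem.cancel} applies on $B(u,d_k)$ to the branch of $R^{-i}\circ R^j$ that sends $u$ to $u'$.

Part (5). The map $R^j$ conjugates $R^n$ to itself. Use Parts (1) and (2) with a larger $M$.

Part (6). If $pn=p'q_{k+1}$, then $p'\le p-1$, and Part (2) gives $p|y_n-y|=p'd_{k+1}+o(d_k)$. This contradicts $|y_n-y|\ge d_k/2>d_{k+1}$.
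\end{proof}

When $d_{k+1}$ is much smaller than $d_k$, the lemma only says that $G$ is close to the identity. We need to know its displacement up to a small relative error.

\begin{proposition}\label{prop.flow}
For each fixed $M$, we have $(G(x)-x)/b\to1$ uniformly on $B(y,Md_k)$ as $k\to\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.levels}(2), we may assume that $b/d_k\to0$. Rescale so that $y=0$ and $d_k=1$. Then $X(z)=G(z)-z$ tends to $0$ locally uniformly on $\C$. Let $m(r)=\max_{|z|=r}|X(z)|$.

\textit{Step 1. The ratio $m(r)/m(1)$ is bounded for each $r$.} Otherwise take $x,s,\eta$ from Lemma \ref{lem.WV}. In the coordinate $w=(z-x)/s$ we have
$$G(w)=w+\eta(e^w+o(1)).$$
This is an Euler scheme for the equation $\dot w=e^w$. So $G^{\lfloor\tau/\eta\rfloor}$ converges to the time $\tau$ map of the flow, uniformly on compact subsets of the domain of the flow. The function $\zeta=-e^{-w}$ maps each strip
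$$\Sigma_l=\{|\im w-(2l+1)\pi|<\pi/2\}$$
conformally onto the right half-plane, and turns the flow into $\zeta\mapsto\zeta+\tau$. Let $D_l\subset\Sigma_l$ be given by $|\zeta-1|<1/2$, and let $N=\lfloor1/\eta\rfloor$.

For fixed $l$, the domain $D_l$ eventually contains a critical value of $G^N$. Indeed, $G^N$ has an inverse branch near $\zeta=5/4$ that converges to $\zeta\mapsto\zeta-1$. In the absence of critical values, this branch would extend to a univalent function on $D_l$. By Koebe's theorem, a limit would be a holomorphic function $\psi$ on $D_l$ with $-e^{-\psi}=\zeta-1$. This is impossible at $\zeta=1$.

So each of $D_1,\dots,D_{2\deg R-1}$ contains a point $R^n(c)$ with $c\in Crit(R)$ and $1\le n\le Nq_{k+1}$. Two of these points come from the same $c$. Hence there are $l\ne l'$, $u\in D_l$ and $u'\in D_{l'}$ with
$$u'=R^p(G^j(u)),\qquad0\le j\le N,\quad0\le p<q_{k+1}.$$
The point $G^j(u)$ lies in a fixed compact subset of $\Sigma_l$, so $p\ne0$. In the coordinate $z$, the points $G^j(u)$ and $u'$ are bounded and their distance is $O(s)=o(1)$. Thus $p$ is a return, and $|y_p-y|=o(d_k)$ by Lemma \ref{lem.levels}(2). This contradicts \eqref{eq.first}.

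\textit{Step 2.} Now put $\eta=m(1)$. By Step 1, we may assume that $X/\eta$ converges to an entire function $Y\not\equiv0$. For small $\tau>0$, the iterates $G^{\lfloor\tau/\eta\rfloor}$ converge on the unit disk to the time $\tau$ map of the vector field $Y$. By Lemma \ref{lem.cancel}, the derivative of this map has modulus $1$ near $0$. Hence $\re Y'=0$ near $0$, and $Y$ is affine.

Finally, $X(F(z))=F(G(z))-F(z)=(1+o(1))X(z)$, and $F$ converges to a translation of length $1$. So $Y$ is periodic, and therefore constant. Thus $X/X(0)\to1$.
\end{proof}

From now on $G^{-1}$ denotes the local inverse of $G$ near $y$. It commutes with $R^n$ for every return $n$. By Proposition \ref{prop.flow} and Cauchy's estimate, $G'=1+o(d_{k+1}/d_k)$. So, for integers $j$ with $jd_{k+1}=O(d_k)$,
\begin{equation}\label{eq.flow}
G^j(x)=x+jb(1+o(1)),\qquad(G^j)'(x)=1+o(1),\qquad x\in B(y,Md_k).
\end{equation}

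\section{Proofs of the main theorems}

\subsection{The isometric case}\label{sec.isometric}

We keep the assumptions of Section \ref{sec.returns}. First we show that no return moves $y$ far from its $G$-orbit. This is where we use the topology of the plane.

\begin{proposition}\label{prop.drift}
Let $n$ be a return of level $k$. If $k$ is large, there is an integer $j=O(d_k/d_{k+1})$ with $|G^j(y_n)-y|\le10d_{k+1}$.
\end{proposition}

\begin{proof}
Rotate so that $b=d_{k+1}>0$, and write $q=q_{k+1}$. By \eqref{eq.flow} we can choose $j=O(d_k/b)$ such that, with
$$\Psi=G^j\circ R^n,\qquad c=\Psi(y)-y,$$
we have $|\re c|\le b$. Suppose that $|c|>10b$ along a sequence $k\to\infty$. Note that $c=O(d_k)$ and $\Psi'\to1$.

\textit{A cycle.} Let $D$ be the disk of radius $b/10$ centered at $y+b/2-bc/|c|$. For $x\in D$, consider the segments $\beta=[x,G(x)]$ and $\alpha_0=[x,\Psi(x)]$. Let $A$ be the signed sum of $|j|$ consecutive powers of $G$ for which $(G-1)A=G^{-j}-1$. Then
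$$\alpha=\alpha_0+\Psi A\beta$$
is a path from $x$ to $R^n(x)$, and it stays within $O(d_k)$ of $y$. Put $\Gamma=S_q\alpha-S_n\beta$. By Lemma \ref{lem.levels}(5), $\Gamma\subset U(G)$. The loop in \eqref{eq.defect} is
$$\Lambda=(G-1)\alpha_0-(\Psi-1)\beta.$$

The four sides of $\Lambda$ lie within $o(b)$ of the sides of the parallelogram with vertices $x$, $x+b$, $\Psi(x)+b$, $\Psi(x)$. Their tangent directions differ from those of the parallelogram by $o(1)$. The angles of the parallelogram are close to right angles. So $\Lambda$ is a Jordan curve, and by the choice of $D$ it surrounds $G(y)=y+b$. By Lemma \ref{lem.levels}(1), the loops $R^i\Lambda$ with $i<q$ are Jordan curves with the same orientation.

\textit{The choice of $x$.} We claim that there are $\eps\in(0,1/2)$, independent of $k$, and a set of $x\in D$ of positive area for which
\begin{equation}\label{eq.avoid}
\Gamma\cap R^i(B(y,\eps b))=\emptyset\qquad\text{for } 0\le i<q.
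\end{equation}
Suppose that \eqref{eq.avoid} fails. By Lemma \ref{lem.levels}(4), the set $\alpha\cup\beta$ then meets $B(p,2\eps b)$, where $p$ is the image of $y$ under a return or under its local inverse. By Lemma \ref{lem.levels}(3), the number of such points $p$ is bounded independently of $\eps$ and $k$.

Fix $p$. The set $\alpha\cup\beta$ consists of $\alpha_0$, $\beta$ and arcs $\Psi G^l\beta$. Such an arc meets $B(p,2\eps b)$ only if $\beta$ meets $B(G^{-l}\Psi^{-1}(p),3\eps b)$. By \eqref{eq.flow}, only a bounded number of values of $l$ can occur as $x$ ranges over $D$. So we have a bounded number of conditions, each saying that $\alpha_0$ or $\beta$ meets a given disk of radius $3\eps b$. The displacements $G(x)-x$ and $\Psi(x)-x$ are constant on $D$ up to $o(b)$. Hence each condition confines $x$ to the $4\eps b$-neighborhood of a line. The excluded area is $O(\eps b^2)$, and the claim follows.

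The set of $x$ for which the orbit of $y$ meets $\Gamma$ or $S_q\Lambda$ lies in countably many smooth curves. Fix $x$ outside this set and satisfying \eqref{eq.avoid}. Put $W=\ind(\Gamma,\cdot)$.

\textit{The contradiction.} Let $l$ be the first index with $d_l<\eps b$, and let $T=q_l$. Then $l>k+1$ and $d_{l-1}\ge\eps b$. By Lemma \ref{lem.levels}(1) at level $l-1$, the maps $R^i$ with $i\le T$ are asymptotically affine on $B(y,10b)$. Since they commute with $G$, we get $y_i\in U(G)$ for $i\le T$. Lemma \ref{lem.index} and \eqref{eq.defect} give
$$W(y_i)-W(y_{i+q})=\ind(S_q\Lambda,y_{i+q}),\qquad0\le i<T.$$
No two of the numbers on the right have opposite signs, and the one with $i=0$ is not zero. Therefore
$$0\neq\sum_{i<T}\bigl(W(y_i)-W(y_{i+q})\bigr)=\sum_{i<q}\bigl(W(y_i)-W(y_{i+T})\bigr).$$
But $y_T\in B(y,\eps b)$, so every term of the last sum vanishes by \eqref{eq.avoid}.
\end{proof}

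\begin{corollary}\label{cor.line}
As $k\to\infty$ the following hold.
\begin{enumerate}
\item For every return $n$, the point $y_n-y$ is at distance $o(d_k)$ from the line $\mathbb Ra$.
\item There is an absolute constant $C_1\ge1$ such that $q_{k+2}d_{k+1}\le C_1q_{k+1}d_k$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition \ref{prop.drift} and \eqref{eq.flow}, the point $y_n-y$ is within $6d_k$ of $\mathbb Rb$. Applying this to each fixed multiple of $n$ improves the bound to $o(d_k)$. The case $n=q_k$ lets us replace $\mathbb Rb$ by $\mathbb Ra$. This proves Part (1).

For Part (2), apply the proposition to the returns $iq_k$ with $0\le i\le L$, where $L$ is a large absolute constant. We get maps $\Psi_i=G^{j_i}F^i$ with $|\Psi_i(y)-y|\le10d_{k+1}$. By \eqref{eq.flow}, $|j_i|d_{k+1}\le2(L+5)d_k$. Two of the points $\Psi_i(y)$, with indices $i<i'$, are within $d_{k+1}/4$ of each other. Hence $\Psi_{i'}\Psi_i^{-1}$ and its inverse move $y$ by less than $d_{k+1}/2$. One of these two maps equals $R^{|n|}$, where
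$$n=(i'-i)q_k+(j_{i'}-j_i)q_{k+1}.$$
By Lemma \ref{lem.levels}(6), $n\ne0$. Thus $q_{k+2}\le|n|$, which gives the bound.
\end{proof}

Put
$$N_k(y,M)=\bigcup_{0\le j<q_{k+1}}R^j(B(y,Md_k)).$$
Since $G$ moves points by less than $d_k$, for large $k$ we have
$$R^j(B(y,Md_k))\subset N_k(y,2M)\qquad\text{for } j\le Mq_{k+1}.$$
For returns $n$ and $m$, let $\Gamma_y(n,m)$ be the cycle \eqref{eq.cycle} built from the segments $[y,y_n]$ and $[y,y_m]$. Write
$$I_y(n,m)=\ind(\Gamma_y(n,m),\cdot),\qquad\Gamma_k(y)=\Gamma_y(q_k,q_{k+1}).$$

\begin{lemma}\label{lem.rank}
For each $M$ there is $M'$ such that the following holds for large $k$. If $n$ and $m$ are $M$-returns of level $k$, then there is $\kappa\in\mathbb Q$ with
$$I_y(n,m)=\kappa\,I_y(q_k,q_{k+1})\qquad\text{on }\C\setminus N_k(y,M').$$
If $0<n<m=q_{k+1}$, we can take $\kappa\ne0$.
\end{lemma}

\begin{proof}
Consider the returns $in+i'q_k+i''q_{k+1}$ with $0\le i,i',i''\le L$. They are at most $(M+2)Lq_{k+1}$. By Corollary \ref{cor.line}(1), their displacements lie within $d_k$ of a segment of length $C(M)Ld_k$. By Lemma \ref{lem.levels}(3), they take at most $C'(M)L^2$ distinct values. So, for a suitable $L=L(M)$, there is a non-trivial relation
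\begin{equation}\label{eq.relation}
in+i'q_k+i''q_{k+1}=0,\qquad|i|,|i'|,|i''|\le L.
\end{equation}
Lemma \ref{lem.levels}(6) shows that $i\neq0$, and that $i'\ne0$ if $0<n<q_{k+1}$. There is a similar relation for $m$.

Take $M'$ large in terms of $M$ and $L$, and restrict all winding numbers to $\C\setminus N_k(y,M')$. By \eqref{eq.base}, the winding number of \eqref{eq.cycle} does not then depend on the base point or on the paths, as long as they stay within $C(M,L)d_k$ of $y$.

For returns $n_1,n_2$ with paths $\alpha_1,\alpha_2$, use the path $\alpha_1+R^{n_1}\alpha_2$ for $n_1+n_2$. This gives
$$\Gamma(n_1+n_2,m)=\Gamma(n_1,m)+R^{n_1}\Gamma(n_2,m).$$
The last term is a cycle $\Gamma(n_2,m)$ based at $y_{n_1}$. So $I_y$ is additive in its first variable, for the returns considered above. It is also antisymmetric. The lemma now follows from \eqref{eq.relation}, after moving the negative terms to the other side. When $m=q_{k+1}$ we get $\kappa=-i'/i$.
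\end{proof}

The next proposition replaces a cycle of level $k$ by a nearby cycle of arbitrarily high level.

\begin{proposition}\label{prop.barrier}
There is a constant $M_0\ge10$ such that the following holds for large $k$ and all $l\ge k$. The cycle $\Gamma_l(y)$ lies in $N_k(y,M_0)$. If $n$ and $m$ are $10$-returns of level $k$, then there is $\kappa\in\mathbb Q$ with
$$I_y(n,m)=\kappa\ind(\Gamma_l(y),\cdot)\qquad\text{on }\C\setminus N_k(y,M_0).$$
\end{proposition}

\begin{proof}
Take $M_0\ge10C_1$, and at least the constant $M'$ of Lemma \ref{lem.rank} for $M=10C_1$. Write $N_k=N_k(y,M_0)$ and $q=q_{k+1}$.

If $0\le jq\le q_{k+2}$, then $jd_{k+1}\le C_1d_k$ by Corollary \ref{cor.line}(2). By \eqref{eq.flow}, the map $G^j$ sends $B(y,M_0d_{k+1})$ into $B(y,M_0d_k)$. Hence $N_{k+1}\subset N_k$. Since $\Gamma_l(y)\subset N_l$, the first assertion follows.

For the second, by Lemma \ref{lem.rank} and induction, it is enough to show that $\ind(\Gamma_{k+1}(y),\cdot)$ is a non-zero rational multiple of $\ind(\Gamma_k(y),\cdot)$ outside $N_k$.

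Write $q_{k+2}=jq+p$ with $0\le p<q$. Then $R^p$ sends $G^j(y)$ to $y_{q_{k+2}}$, so $p$ is a $2C_1$-return. Also $p\ne0$, because $|G^j(y)-y|>d_{k+1}/2$. With $\beta=[y,G(y)]$ we have
$$-\Gamma_{k+1}(y)=S_q[y,y_{q_{k+2}}]-S_{jq+p}\beta.$$
Replace the segment $[y,y_{q_{k+2}}]$ by the path
$$[y,y_p]+R^p(1+G+\dots+G^{j-1})\beta.$$
It has the same endpoints and lies in $B(y,M_0d_k)$, so the winding number outside $N_k$ does not change. The new cycle is $S_q[y,y_p]-S_p\beta=\Gamma_y(p,q)$. The last assertion of Lemma \ref{lem.rank} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.metric}]
Fix a density point $y$ of $K_1$, put $L=3M_0+2$, and let $k\to\infty$. Rotate so that $a=d_k>0$. There are points $y^\pm\in K_1$ with
$$y^\pm=y\pm iLd_k+o(d_k).$$
We will show that, for large $k$, the disk $D=B(y+d_k/2,d_k/4)$ lies in the Fatou set. This is absurd, since $y$ is a density point of $J(R)$.

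\textit{Step 1. The levels of $y^\pm$.} Denote the times and distances of $y^\pm$ by $q_l^\pm$ and $d_l^\pm$. Choose $l=l^\pm$ with $q_l^\pm<q_{k+1}\le q_{l+1}^\pm$. Then $l\to\infty$, since each $q_l$ is bounded on $K_1$.

We compare the two points by means of Lemma \ref{lem.levels}(2). Applying \eqref{eq.first} to $y^\pm$ and the time $q_k$ gives $d_l^\pm\le3d_k$. So $q_l^\pm$ is a return of level $k$ for $y$, and \eqref{eq.first} for $y$ gives $d_l^\pm\ge d_k/3$.

Let $j\le k+3$ be the first index with $d_j<d_k/8$. By Corollary \ref{cor.line}(2), $q_j\le C_2q_{k+1}$, where $C_2=(8C_1)^2$. The return $q_j$ moves $y^\pm$ by less than $d_k/6$. Hence $q_{l+1}^\pm\le C_2q_{k+1}$, and
$$N^\pm:=N_l(y^\pm,M_0)\subset\bigcup_{j<C_2q_{k+1}}R^j(B(y^\pm,3M_0d_k)).$$
By Corollary \ref{cor.line}(1) and the choice of $L$, no return sends a point of $B(y^\pm,3M_0d_k)$ into $D$. So $D$ misses $N^+\cup N^-$.

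Both sets $N^\pm$ lie in
$$N=\bigcup_{j<C_2q_{k+1}}R^j(B(y,3Ld_k)).$$
By Parts (1) and (5) of Lemma \ref{lem.levels}, the set $N$ is bounded and contained in $U(F)$.

\textit{Step 2. Two cycles that enclose $D$.} Put $n=q_k$ and $m=q_{k+1}-q_k$. These are returns for $y$, with displacements $a$ and $b-a+o(d_k)$. They are also $10$-returns of level $l$ for $y^\pm$. Let
$$W=I_{y^-}(n,m)-I_{y^+}(n,m),$$
and apply \eqref{eq.base} with $\sigma=[y^-,y^+]$.

The loop $Q_n$ is a positively oriented Jordan curve surrounding $D$. Since $\re(b-a)<-d_k/2$, the loop $Q_m$ is a negatively oriented Jordan curve. So every term of $S_mQ_n-S_nQ_m$ has non-negative winding number. Hence $W\ge1$ on $D$, and $W=0$ outside $N$.

\textit{Step 3. The trap.} Now fix a large $k$. For every large $j$, Proposition \ref{prop.barrier} gives a rational combination $\Theta_j$ of $\Gamma_j(y^+)$ and $\Gamma_j(y^-)$ such that $W_j=\ind(\Theta_j,\cdot)$ equals $W$ outside $N^+\cup N^-$. Thus
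$$\Theta_j\subset N,\qquad W_j\ge1\ \text{ on } D,\qquad W_j=0\ \text{ outside } N.$$
By \eqref{eq.defect}, the cycle $F\Theta_j-\Theta_j$ is a combination of loops that shrink, as $j\to\infty$, to the finitely many points $R^i(y^\pm)$ with $i<q_k$.

Let $E$ be the union of the orbits of $y^\pm$ and of all the cycles $\Gamma_j(y^\pm)$. It has zero area. Suppose that $u\in N$ and that $u,F(u)\notin E$. Then Lemma \ref{lem.index} gives
$$W_j(u)-W_j(F(u))=\ind(F\Theta_j-\Theta_j,F(u))=0$$
for all large $j$.

The $F$-orbit of almost every $u\in D$ avoids $E$. For such $u$, induction on $i$ shows that $W_j(F^i(u))\ge1$ for all large $j$, and hence that $F^i(u)\in N$. By continuity, the iterates of $F$ are uniformly bounded on $D$. So $D$ lies in the Fatou set.
\end{proof}

\subsection{Invariant measures}

A point $z\in J(R)$ is \textit{conical} if there are $r>0$ and $n_i\to\infty$ such that the branch of $R^{-n_i}$ sending $R^{n_i}(z)$ to $z$ exists on the spherical disk of radius $r$ around $R^{n_i}(z)$, and the images of these disks shrink to $z$. We use two known facts.

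\begin{enumerate}
\item[(a)] For an ergodic invariant probability measure with positive Lyapunov exponent, almost every point is conical (\cite{Led}, \cite[Section 11.2]{PU}).
\item[(b)] If an invariant line field is supported on a set that contains a set of conical points of positive area, then $R$ is a flexible Latt\`es map (\cite[Lemma 3.16 and the proof of Theorem 3.17]{Mc}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th.measures}]
Let $h$ be the density of $\nu$ with respect to spherical area, and let $\|R'\|$ be the spherical derivative. Invariance means that, almost everywhere,
\begin{equation}\label{eq.transfer}
h(z)=\sum_{R(u)=z}\frac{h(u)}{\|R'(u)\|^2}.
\end{equation}
Hence the function
$$\psi=\log\frac{(h\circ R)\,\|R'\|^2}{h}$$
is non-negative $\nu$-almost everywhere. It vanishes at $u$ exactly when $u$ is the only preimage of $R(u)$ at which $h>0$.

By Birkhoff's theorem, the averages of $\log\|R'\|$ converge $\nu$-almost everywhere to the Lyapunov exponent $\chi\in[-\infty,\infty)$. The averages of $\psi$ converge to its conditional expectation $\psi^*\in[0,\infty]$ with respect to the invariant sets. By Poincar\'e recurrence, $\log h(R^n(z))$ is bounded along a subsequence. So $2\chi=\psi^*\ge0$, and $\psi=0$ almost everywhere on the invariant set $\{\chi=0\}$.

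Let $K$ be the set of points of $J(R)$ along whose whole forward orbit $0<h<\infty$, $\psi=0$ and \eqref{eq.transfer} holds. It contains $\nu$-almost all of $\{\chi=0\}$. The map $R$ sends $K$ injectively into itself, and it preserves $\sqrt h$ times the spherical metric on $K$. By Theorem \ref{th.metric}, $K$ has zero area. Thus $\chi>0$ almost everywhere.

The rest is Theorem \ref{th.known}, whose short proof we recall. By (a) and the ergodic decomposition, $\nu$-almost every point is conical. Suppose that $R(A)\subset A$ and $\nu(A)>0$. Koebe's theorem at a conical density point of $A$ shows that $A$ has full area in a disk meeting $J(R)$. Hence $A$ has full area in $\bC$. Apply this to $J(R)$, to $\{h>0\}$ with a null set removed, and to invariant sets. We find that $J(R)=\bC$, and that $\nu$ is equivalent to area and ergodic.

The average of two such measures is again ergodic, so they coincide. Finally, a transformation of zero entropy is invertible modulo null sets, while $R$ is not injective on any set of full area. So the entropy is positive.
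\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.ruelle}]
Let $\mathcal L$ be the transfer operator of $R$ with respect to area. It preserves integrals, and $|R_*\phi|\le\mathcal L|\phi|$.

If $R_*\phi=\lambda\phi$ with $|\lambda|=1$, then equality holds almost everywhere. So the restriction of $|\phi|$ to $J(R)$ is an invariant density. By Theorem \ref{th.measures} and (a), we have $J(R)=\bC$ and $\phi\ne0$ almost everywhere, and almost every point is conical. If $\lambda=1$, equality in the triangle inequality shows that $\bar\phi/|\phi|$ is an invariant line field. Now apply (b).

For Part (2) we use the stochastic ergodic theorem \cite[Section 3.4]{Krengel}. It says that the Ces\`aro averages of $\mathcal L^j|\phi|$ converge in measure to an integrable invariant function. By Theorem \ref{th.measures}, this function vanishes on $J(R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.weak}]
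Suppose that $\nu$ is an absolutely continuous invariant probability measure with $\nu(P(R))>0$. Since $P(R)$ is forward invariant, the restriction of $\nu$ to $P(R)$ is invariant. The postcritical set meets the rotation domains in finitely many analytic curves and points. So this restriction lives on $J(R)$. By Theorem \ref{th.measures}, it is equivalent to area. Hence $P(R)=J(R)=\bC$, and almost every point is conical.

If $R$ were also structurally stable, it would have a non-trivial quasiconformal deformation, and hence an invariant line field. By (b) it would be a flexible Latt\`es map. But a postcritically finite map is not structurally stable.

The last assertion follows because structural stability is open and dense \cite{MSS,McS}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avila} A. Avila, \emph{Infinitesimal perturbations of rational maps}, Nonlinearity \textbf{15} (2002), 695--704.

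\bibitem{AL} A. Avila and M. Lyubich, \emph{Lebesgue measure of Feigenbaum Julia sets}, Ann. of Math. \textbf{195} (2022), 1--88.

\bibitem{BS} I. Benjamini and O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001), no. 23.

\bibitem{Biswas} K. Biswas, \emph{Positive area and inaccessible fixed points for hedgehogs}, Ergodic Theory Dynam. Systems \textbf{36} (2016).

\bibitem{BC} X. Buff and A. Ch\'eritat, \emph{Quadratic Julia sets with positive area}, Ann. of Math. \textbf{176} (2012), 673--746.

\bibitem{CMfix} C. Cabrera and P. Makienko, \emph{On the fixed points of the Ruelle operator}, arXiv:1503.01430.

\bibitem{CMaut} C. Cabrera and P. Makienko, \emph{On automorphic measures, Lyapunov exponents, and instability of rational maps}, arXiv:2606.10007.

\bibitem{CMP} C. Cabrera, P. Makienko and A. Poirier, \emph{On N\"orlund-Voronoi summability and instability of rational maps}, arXiv:1702.03972.

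\bibitem{Dobbs} N. Dobbs, \emph{Measures with positive Lyapunov exponent and conformal measures in rational dynamics}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2803--2824.

\bibitem{Hayman} W. K. Hayman, \emph{The local growth of power series: a survey of the Wiman-Valiron method}, Canad. Math. Bull. \textbf{17} (1974), 317--358.

\bibitem{Krengel} U. Krengel, \emph{Ergodic theorems}, de Gruyter, Berlin, 1985.

\bibitem{Led} F. Ledrappier, \emph{Quelques propri\'et\'es ergodiques des applications rationnelles}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{299} (1984), 37--40.

\bibitem{Levin} G. Levin, \emph{On an analytic approach to the Fatou conjecture}, Fund. Math. \textbf{171} (2002), 177--196.

\bibitem{LevinFix} G. Levin, \emph{Fixed points of the Ruelle-Thurston operator and the Cauchy transform}, arXiv:2002.03430.

\bibitem{Lim} W. R. Lim, \emph{Wandering continua, renormalization, and Lebesgue measure on Julia sets}, arXiv:2611.05949.

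\bibitem{Lyu} M. Lyubich, \emph{On typical behavior of the trajectories of a rational mapping of the sphere}, Soviet Math. Dokl. \textbf{27} (1983), 22--25.

\bibitem{Mak} P. Makienko, \emph{Remarks on Ruelle operator and invariant line fields problem II}, arXiv:math/0110272.

\bibitem{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 193--217.

\bibitem{Mc} C. McMullen, \emph{Complex dynamics and renormalization}, Ann. of Math. Stud., vol. 135, Princeton University Press, 1994.

\bibitem{McS} C. McMullen and D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics III}, Adv. Math. \textbf{135} (1998), 351--395.

\bibitem{PM} R. P\'erez-Marco, \emph{Sur une question de Dulac et Fatou}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{321} (1995), 1045--1048.

\bibitem{Pet} C. L. Petersen, \emph{The intersection of nested filled-in little Julia sets have zero area}, arXiv:2610.33328.

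\bibitem{PRW} N. Prochorov, L. Rempe and J. Waterman, \emph{Absence of bounded-orbit wandering domains}, arXiv:2609.28279.

\bibitem{PU} F. Przytycki and M. Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, London Math. Soc. Lecture Note Ser., vol. 371, Cambridge University Press, 2010.

\bibitem{Rees} M. Rees, \emph{Positive measure sets of ergodic rational maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 383--407.

\bibitem{Ye} Z. Ye, \emph{Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.

\bibitem{YCZ} Ye, Chen and Zhao, \emph{No invariant line fields}, Hexagon preprint 2612.05773 (2026), as cited in \emph{Local connectivity and rigidity of complex polynomials}, arXiv:2612.49748.

\end{thebibliography}

\end{document}
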